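\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\T}{\mathcal T(S)}
\newcommand{\Tbar}{\overline{\mathcal T(S)}}
\newcommand{\Orb}{\mathcal O}
\newcommand{\Mod}{{\rm Mod}(S)}
\newcommand{\CAT}{{\rm CAT}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Id}{\operatorname{Id}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\begin{document}
\title[Weil-Petersson convex cores]{Weil-Petersson convex cores and
negative curvature for surface group extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a subgroup of the mapping class group is convex cocompact
if and only if it acts cocompactly on a closed subset of Teichm\"uller
space which is convex for the Weil-Petersson metric. We deduce that
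every word hyperbolic extension of the fundamental group of a closed
surface acts convex cocompactly on a Hadamard manifold of pinched
negative curvature. In particular, all these groups are $\CAT(-1)$.
\end{abstract}

\maketitle

\section{Introduction}

Consider an oriented surface $S$ of genus $g\geq 0$ with $m\geq 0$
punctures, where $3g-3+m\geq 2$, and equip its \emph{Teichm\"uller space}
$\T$ with the \emph{Weil-Petersson metric}. This is a $\CAT(0)$-space of
negative sectional curvature on which the \emph{extended mapping class
group} $\Mod$ acts isometrically. The metric is incomplete, its curvature
is not pinched, and the completion $\Tbar$ is not locally compact.
Distances, geodesics and convex sets in $\T$ are always understood with
respect to this metric.

Hamenst\"adt \cite{H10} showed that, in spite of these defects, a
non-elementary subgroup of $\Mod$ with a pseudo-Anosov element acts on
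its \emph{limit set} in the visual boundary $\partial\Tbar$ much as a
Kleinian group does. For a Kleinian group, the passage from the limit set
to the geometry of the group is provided by the convex hull. For
subgroups of $\Mod$, a theory of convex hulls has been missing. Farb and
Mosher \cite{FM02}, who point this out, defined \emph{convex cocompact}
subgroups by a coarse condition instead. By \cite{KL08,H05}, a finitely
generated subgroup satisfies their condition if and only if its orbit map
to the curve graph of $S$ is a quasi-isometric embedding. Our first
result says that these groups have a convex core in the literal sense.

\begin{theo}\label{core}
A subgroup $G<\Mod$ is convex cocompact if and only if it acts
cocompactly on a non-empty closed convex subset $C$ of $\T$. In this case
the following holds.
\begin{enumerate}
\item After rescaling, $C$ is a proper $\CAT(-1)$-space.
\item The limit set of $G$ in $\partial\Tbar$ is equivariantly
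homeomorphic to the Gromov boundary of $G$, and $C$ contains every
geodesic line joining two of its points.
\end{enumerate}
\end{theo}

For closed $S$, the main interest of convex cocompact groups lies in
their relation to extensions
\[1\to\pi_1(S)\to\Gamma\to Q\to 1.\]
The group $\Gamma$ is word hyperbolic if and only if the monodromy
$Q\to\Mod$ has finite kernel and convex cocompact image \cite{FM02,H05}.
For $Q=\mathbb Z$, Thurston's hyperbolization theorem turns this coarse
negative curvature into a negatively curved metric. Nothing of this kind
follows from hyperbolicity alone: a recent preprint \cite{O26} constructs
a hyperbolic group with no geometric action on a $\CAT(0)$-space. The
usual gluing theorems do not apply either, since $\pi_1(S)$ is
exponentially distorted in $\Gamma$ when $Q$ is infinite. The closest
result we know is due to Mj \cite{Mj19}, with Manning and Sageev, who
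cubulates the extensions by a special class of free groups. To our
knowledge it was open whether every hyperbolic surface-by-free group is
$\CAT(0)$. Our main result is a hyperbolization theorem, in variable
curvature, for all surface group extensions.

\begin{theo}\label{main}
Let $S$ be closed of genus $g\geq 2$. For a group $\Gamma$ containing
$\pi_1(S)$ as a normal subgroup, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is word hyperbolic.
\item $\Gamma$ acts properly and cocompactly by isometries on a proper
$\CAT(-1)$-space.
\item $\Gamma$ acts properly by isometries on a Hadamard manifold of
dimension $6g-4$ and pinched negative curvature, and the action is
cocompact on a non-empty closed convex subset.
\end{enumerate}
\end{theo}

Thus any bundle with fiber $S$ over a closed surface whose fundamental
group is hyperbolic is homotopy equivalent to a compact negatively curved
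manifold with convex boundary. We do not obtain a negatively curved
metric on the four-manifold itself (see \cite{KL24} for this question),
and we do not construct new convex cocompact groups. For bundles over the
circle there is no loss of dimension, and the metric has an additional
property.

\begin{theo}\label{minimal}
The mapping torus of a pseudo-Anosov diffeomorphism of a closed surface
admits a metric of negative sectional curvature for which all fibers are
minimal surfaces.
\end{theo}

The hyperbolic metric does not have this property in general
\cite{Ha15}, and it is unknown to us whether it ever does (compare
\cite{WW19}). Three-manifolds built over Weil-Petersson geodesics were
studied in \cite{Hu07,GGH10}. The metric used in \cite{GGH10} has minimal
fibers, and the one in \cite{Hu07} has curvature of both signs.

In manifolds of pinched negative curvature, convex hulls are controlled
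by the work of Anderson \cite{A83} and Bowditch \cite{Bo94}. Without
pinching this control can fail \cite{An94}. In Section 2 we give a
substitute which is valid in any $\CAT(0)$-space. It bounds the distance
from the convex hull of an orbit to the orbit. Since large balls in $\T$
are not precompact, it remains to keep the hull away from the completion
locus. In Section 3 we construct a convex barrier for each simple closed
curve, and in Section 4 we use these barriers inductively to prove
Theorem \ref{core}. Section 5 contains a curvature computation for the
Teichm\"uller curve and the proof of Theorem \ref{minimal}. Theorem
\ref{main} is proved in Section 6.

\section{Convex hulls in $\CAT(0)$-spaces}

In this section $(X,d)$ is an arbitrary $\CAT(0)$-space. We refer to
\cite{BH99} for background. The \emph{convex hull} of a subset of $X$ is
the smallest closed convex set containing it. We use convex hulls only
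through the following maximum principle.

\begin{lemma}\label{maxprinciple}
Let $C$ be the convex hull of a set $\Orb\subset X$ and let
$U\subset C-\Orb$ be open in $C$. Let $\psi:\overline U\to\mathbb R$ be
continuous, and convex along every geodesic arc contained in
$\overline U$. If $\psi\leq M$ on $\overline U-U$, then $\psi\leq M$ on
$U$.
\end{lemma}
\begin{proof}
The set $W=\{x\in U\mid\psi(x)>M\}$ is open in $C$, and $\psi\leq M$ on
$\overline W-W$. A geodesic with endpoints in $C-W$ which meets $W$ has a
subarc with interior in $W$ and endpoints in $\overline W-W$. This
contradicts convexity of $\psi$. Thus $C-W$ is closed and convex. Since
it contains $\Orb$, the set $W$ is empty.
\end{proof}

Following Bestvina and Fujiwara \cite{BF09}, a geodesic arc $\gamma$ is
\emph{$B$-contracting} if the nearest point projection to $\gamma$ maps
every ball disjoint from $\gamma$ to a set of diameter at most $B$.
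Suppose that all subarcs of $\gamma$ are $B$-contracting. Then $\gamma$
is at bounded Hausdorff distance from any quasi-geodesic with the same
endpoints, and the bound depends only on $B$ and on the quasi-geodesic
constants \cite{Su14}. Moreover, if $p$ is the projection of a point $x$
to $\gamma$, then
\begin{equation}\label{thin}
d(x,y)\geq d(x,p)+d(p,y)-(6B+2)\quad\text{for all }y\in\gamma
\end{equation}
(see \cite{BF09} and Lemma 2.1 of \cite{H10}).

\begin{proposition}\label{bounded}
Let a finitely generated group $G$ act isometrically on $X$ so that the
orbit map $G\to\Orb=Gx_0$ is a quasi-isometric embedding. Assume that for
some $B$, all subarcs of geodesics with endpoints in $\Orb$ are
$B$-contracting. Then the convex hull of $\Orb$ is contained in a bounded
neighborhood of $\Orb$.
\end{proposition}
\begin{proof}
The number of points of $\Orb$ in a ball centered in $\Orb$ grows at most
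exponentially with the radius. In particular, each $x\in X$ has a nearest
point $a_0\in\Orb$. Write $r=d(x,a_0)$.

Let $a\in\Orb$ and let $p$ be the projection of $x$ to the geodesic
$[a_0,a]$. The points $a_0,a$ are joined by a uniform quasi-geodesic in
$\Orb$. Therefore $[a_0,a]$ lies in the $D$-neighborhood of $\Orb$ for a
constant $D$, and $d(x,p)\geq r-D$. Inequality (\ref{thin}) for $y=a_0$
yields $d(p,a_0)\leq D+6B+2$. Using it again for $y=a$, we find a
constant $K$ such that
\begin{equation}\label{gate}
d(x,a)\geq r+s_a,\quad\text{where }s_a=\max\{d(a,a_0)-K,0\}.
\end{equation}

Put $T=(K+1)^2+2$ and define
\[F(x)=-T\log\sum_{a\in\Orb}\exp\bigl(-d(x,a)^2/2T\bigr).\]
The series converges locally uniformly. By (\ref{gate}) and the growth
bound, there is a constant $K'$ with
\begin{equation}\label{compare}
r^2/2-K'\leq F(x)\leq r^2/2.
\end{equation}

Let $c$ be a unit speed geodesic with $c(0)=x$ in its interior. Put
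$f_a(t)=d(c(t),a)^2/2$, and let $p_a$ be the right derivative of $f_a$ at
$0$. Since $f_a(t)-t^2/2$ is convex, $f_a(t)\geq f_a(0)+p_at+t^2/2$. Hence
$F\circ c$ is bounded from below by the smooth function
\[F_0(t)=t^2/2-T\log\sum_a\exp\bigl(-(f_a(0)+p_at)/T\bigr),\]
with equality at $t=0$. We have $F_0''(0)=1-V/T$, where $V$ is the
variance of the numbers $p_a$ for the probability weights $w_a$
proportional to $\exp(-f_a(0)/T)$.

Any four points of a $\CAT(0)$-space satisfy the quadrilateral inequality
\[|d(x,a)^2-d(y,a)^2-d(x,b)^2+d(y,b)^2|\leq 2d(x,y)d(a,b)\]
(see Section 2.1 of \cite{KS93}). It implies
$|p_a-p_{a_0}|\leq d(a,a_0)$. By (\ref{gate}) we also have
$w_a\leq\exp(-rs_a/T-s_a^2/2T)$. Therefore
\[V\leq\sum_aw_a\,d(a,a_0)^2\leq(K+1)^2+
e^{-r/T}\sum_{s_a>1}d(a,a_0)^2e^{-s_a^2/2T}.\]
The last sum is bounded independently of $a_0$. Thus there is $r_0>0$
such that $F_0''(0)>0$ whenever $r\geq r_0$. By (\ref{compare}), the
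restriction of $F$ to a geodesic has no interior maximum of value bigger
than $r_0^2/2$. So the closed set $\{F\leq r_0^2/2\}$ is convex. Again by
(\ref{compare}), it contains $\Orb$ and lies in a bounded neighborhood of
$\Orb$.
\end{proof}

{\bf Remark:} If $X$ is proper, then $G$ acts cocompactly on the hull.
Since all geodesics in a $\CAT(-1)$-space are uniformly contracting, the
proposition shows for example that a quasi-convex subgroup of a
$\CAT(-1)$-group is a $\CAT(-1)$-group.

\section{Length and twist in Weil-Petersson space}

The goal of this section is a convex function which tends to infinity
when a given curve is pinched, but which is insensitive to the pinching
of curves disjoint from it. A \emph{curve} is the isotopy class of an
essential simple closed curve, and $\ell_\alpha:\T\to(0,\infty)$ is the
length function of the curve $\alpha$. All constants may depend on $S$.

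We use the collar lemma and Bers' theorem \cite{Bu92} freely. Thus two
crossing curves can not both have length at most one. Every point of $\T$
has a pants decomposition of uniformly bounded length, and a multi-curve
of length at most $L$ extends to a pants decomposition whose length is
bounded in terms of $L$.

\begin{lemma}\label{length}
\begin{enumerate}
\item The function $\ell_\alpha$ is strictly convex along geodesics.
\item For every $L>0$, the norms of $d\ell_\alpha$ and of
$\Hess\ell_\alpha$ on $\{\ell_\alpha\leq L\}$ are bounded by a constant
depending only on $L$.
\item For every $\epsilon>0$ there is $c(\epsilon)>0$ such that
$\Vert d\log\ell_\alpha\Vert\leq c(\epsilon)$ at every point where
$\alpha$ and all curves crossing $\alpha$ have length at least
$\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two parts are due to Wolpert. Part (1) is the main result of
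\cite{W87}. By \cite{W08} (see Section 1.3 there), on the set where a
pants decomposition $P$ has length at most $L'$, the Weil-Petersson
metric is comparable to $\sum_{\alpha\in P}\Hess\ell_\alpha$, and it
dominates a multiple of $\sum_{\alpha\in P}(d\ell_\alpha^{1/2})^2$. The
constants depend only on $L'$. This gives (2).

For (3), represent a tangent vector by a harmonic Beltrami differential
$\mu$, so that $|d\ell_\alpha(\mu)|\leq\int_\alpha|\mu|$. The geodesic
$\alpha$ avoids the cusp regions and the collars of all curves of length
less than $\epsilon$. So the injectivity radius along $\alpha$ is bounded
from below in terms of $\epsilon$. By the mean value inequality, $|\mu|$
is bounded along $\alpha$ by a multiple of the $L^2$-norm of $\mu$.
\end{proof}

By part (2), a shortest curve at $x$ has uniformly bounded length on a
ball of fixed radius about $x$. Hence the map $\Upsilon$ from $\T$ to the
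curve graph $\mathcal C(S)$ which selects a shortest curve is coarsely
Lipschitz.

Let $\beta$ be a curve crossing $\alpha$, and fix crossing lifts
$\tilde\alpha,\tilde\beta$ to the universal covering of $S$. For
$x\in\T$, project the endpoints of $\tilde\beta$ orthogonally to the
geodesic $\tilde\alpha$. As in \cite{Mi96}, the \emph{twist}
$\tw_\alpha(\beta,x)$ is the signed distance from the projection of the
left endpoint to the projection of the right endpoint, divided by
$\ell_\alpha(x)$. It is continuous in $x$. Denote by $d_\alpha$ the
annular projection distance of \cite{MM00}. Counting intersections in the
annular cover shows that for a universal constant $c_0$,
\begin{equation}\label{twistdiff}
\bigl|\,|\tw_\alpha(\beta,x)-\tw_\alpha(\beta',x)|-
d_\alpha(\beta,\beta')\bigr|\leq c_0.
\end{equation}

We also need the standard estimate for length in terms of twist (Lemma
7.2 of \cite{CRS08}) in the following case. Let $Y\subset S$ be a
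one-holed torus or a four-holed sphere, and let $\ell_{\partial Y}$ be
the sum of the lengths of its boundary curves. Let $\alpha,\beta$ be
curves in $Y$ which cross minimally, so that $i(\alpha,\beta)\in\{1,2\}$.
If $\ell_\alpha(x)$ and $\ell_{\partial Y}(x)$ are at most $L$, then
\begin{equation}\label{broken}
\frac{\ell_\beta(x)}{i(\alpha,\beta)}=2\log\frac1{\ell_\alpha(x)}+
\ell_\alpha(x)\,|\tw_\alpha(\beta,x)|+O(1),
\end{equation}
where the error is bounded in terms of $L$.

For the remainder of this section, fix a curve $\alpha$ and a curve
$\beta_0$ crossing it, and write
\[\theta_\alpha(x)=|\tw_\alpha(\beta_0,x)|.\]
No constant below depends on $\alpha$ or $\beta_0$. Results of the type
of the second part of the next lemma go back to Wolpert; see
\cite{BMM11}.

\begin{lemma}\label{twist}
\begin{enumerate}
\item For every curve $\beta$ crossing $\alpha$ and every $x\in\T$,
\[|\theta_\alpha(x)-d_\alpha(\beta,\beta_0)|\leq
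c_0+2+2\ell_\beta(x)/\ell_\alpha(x).\]
\item For all $\epsilon,R>0$ there is $n>0$ such that $\theta_\alpha$
varies by at most $n$ along any geodesic of length at most $R$ on which
$\ell_\alpha\geq\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p=\tilde\alpha\cap\tilde\beta$ and let $b$ be one of the two deck
transformations which translate $\tilde\beta$ by $\ell_\beta$. The lift
$b\tilde\alpha$ is disjoint from $\tilde\alpha$ and from its own
translates along $\tilde\alpha$. Hence its projection to $\tilde\alpha$
is an interval of length at most $\ell_\alpha$. This interval contains
the projections of $bp$ and of the attracting endpoint of $b$. So both
endpoints of $\tilde\beta$ project to within distance
$\ell_\alpha+\ell_\beta$ of $p$. Thus
$|\tw_\alpha(\beta,x)|\leq 2+2\ell_\beta/\ell_\alpha$, and (1) follows
from (\ref{twistdiff}).

If $\ell_\alpha(x)\geq\epsilon$, then $\alpha$ is crossed by a curve
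$\beta$ whose length at $x$ is bounded in terms of $\epsilon$. Indeed,
either $\alpha$ crosses a Bers pants decomposition, or it belongs to it
and we apply (\ref{broken}) to a dual curve of bounded twist. By Lemma
\ref{length}(2), the length of $\beta$ remains bounded on a ball about
$x$ whose radius depends only on $\epsilon$. By (1), the variation of
$\theta_\alpha$ on the part of the geodesic in this ball is bounded. A
bounded number of such balls covers the geodesic.
\end{proof}

The length of a single curve crossing $\alpha$ is convex and blows up as
$\alpha$ is pinched, but it blows up along other strata as well. We
therefore switch between many such curves.

\begin{proposition}\label{barrier}
For every $L>0$ there is $b=b(L)>0$ with the following property. There is
a continuous function $\phi$ on the convex set $\{\ell_\alpha\leq L\}$
such that
\[\bigl|\phi-2\log(1/\ell_\alpha)-\ell_\alpha\theta_\alpha\bigr|\leq b,\]
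and such that $\phi+b\,d(\cdot,o)^2$ is convex for every $o\in\T$.
\end{proposition}
\begin{proof}
Write $w=2\log(1/\ell_\alpha)+\ell_\alpha\theta_\alpha$. Consider all
one-holed tori and four-holed spheres $Y$ containing $\alpha$ as a
non-peripheral curve. In each $Y$ choose a curve $\beta_Y$ which crosses
$\alpha$ minimally. After applying a power of the Dehn twist about
$\alpha$, we may assume that $d_\alpha(\beta_Y,\beta_0)$ is bounded by a
universal constant.

There is $L_1>0$ such that for each point of $\{\ell_\alpha\leq L\}$,
some $Y$ satisfies $\ell_{\partial Y}\leq L_1$. By (\ref{twistdiff}) and
(\ref{broken}) there is $c=c(L)>0$ with
\[|\ell_{\beta_Y}/i(\alpha,\beta_Y)-w|\leq c\quad\text{on }
\{\ell_\alpha\leq L,\ \ell_{\partial Y}\leq 3L_1\}.\]
Define
\[\phi_Y=\frac{\ell_{\beta_Y}}{i(\alpha,\beta_Y)}-
\frac{3c}{L_1}\,\ell_{\partial Y},\qquad
\phi(x)=\max\{\phi_Y(x)\mid\ell_{\partial Y}(x)\leq 3L_1\}.\]
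The maximum is taken over a finite non-empty set, and
$w-4c\leq\phi\leq w+c$. If $2L_1\leq\ell_{\partial Y}\leq 3L_1$, then
$\phi_Y\leq w-5c$. So the maximum is only attained for
$\ell_{\partial Y}<2L_1$. Consequently, near any point $x$, the function
$\phi$ is the maximum of the fixed finite family of those $\phi_Y$ with
$\ell_{\partial Y}(x)\leq 5L_1/2$. By parts (1) and (2) of Lemma
\ref{length}, the Hessians of these functions are bounded from below near
$x$ by a constant depending only on $L$. Since the second derivative of
$d(\cdot,o)^2$ along a unit speed geodesic is at least $2$, the
proposition follows.
\end{proof}

\section{Convex cocompact groups of isometries}

In this section we prove Theorem \ref{core}. Until the end of the proof
of Proposition \ref{thick}, let $G<\Mod$ be convex cocompact. Fix
$x_0\in\T$, write $\Orb=Gx_0$, and let $C$ be the convex hull of $\Orb$
in $\T$. This set is $G$-invariant. Constants may now depend on $G$ and
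$x_0$.

Let $\nu$ be a Bers marking of $x_0$, viewed as a finite collection of
curves which fills $S$. The next lemma is well known (compare
\cite{KL08}).

\begin{lemma}\label{cobounded}
The projections of $G\nu$ to the curve graphs of all proper essential
subsurfaces of $S$, including annuli, have uniformly bounded diameter.
\end{lemma}
\begin{proof}
Let $h_0,\dots,h_k$ be a geodesic in a Cayley graph of $G$ and let $Y$ be
a proper subsurface. The markings $h_i\nu$ follow a uniform
quasi-geodesic in $\mathcal C(S)$, and consecutive ones have uniformly
close projections to $Y$. For a large constant $D$, the indices for which
$h_i\nu$ is $D$-close to $\partial Y$ lie in an interval of bounded
length. The parts of the sequence before and after this interval are
uniformly close to geodesics in $\mathcal C(S)$ which stay far from
$\partial Y$. Their projections to $Y$ are bounded by the bounded
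geodesic image theorem of \cite{MM00}.
\end{proof}

\begin{lemma}\label{radius}
There is $R>0$ such that every point of $C$ has distance at most $R$ from
$\Orb$.
\end{lemma}
\begin{proof}
We verify the hypotheses of Proposition \ref{bounded}. The orbit map
$G\to\T$ is a quasi-isometric embedding, because this holds for its
composition with the coarsely Lipschitz map $\Upsilon$.

Brock, Masur and Minsky proved that a geodesic arc remains in the
$\epsilon$-thick part of $\T$ if its endpoints are $\epsilon'$-thick and
their Bers markings have projection distance at most $K$ in all proper
subsurfaces. Here $\epsilon>0$ depends only on $\epsilon'$ and $K$. (This
is the version for segments of Theorem 1.1 of \cite{BMM11}; see Section 4
there.) By Lemma \ref{cobounded}, it applies to all geodesics with
endpoints in $\Orb$. Finally, geodesics in the $\epsilon$-thick part are
$B(\epsilon)$-contracting by Lemma 3.2 of \cite{H10}.
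\end{proof}

The main step is the following.

\begin{proposition}\label{thick}
There is $\epsilon>0$ such that $\ell_\alpha\geq\epsilon$ on $C$ for
every curve $\alpha$.
\end{proposition}
\begin{proof}
Let $\epsilon_0\in(0,1/2]$ be smaller than the systole of $x_0$, and put
$V_\alpha=\{\ell_\alpha\leq\epsilon_0\}$. For each $\alpha$, define
$\theta_\alpha$ as in Section 3, using a curve $\beta_0\in\nu$ which
crosses $\alpha$. There are $n,\delta>0$ such that the following holds
for all $\alpha$ and all curves $\alpha'$ crossing $\alpha$.
\begin{itemize}
\item[(a)] $\theta_\alpha\leq n$ on $\Orb$.
\item[(b)] $\theta_\alpha$ varies by at most $n$ along a geodesic of
length at most $R+1$ on which $\ell_\alpha\geq\epsilon_0$.
\item[(c)] $\theta_\alpha$ varies by at most $n$ on $V_{\alpha'}$.
\item[(d)] $d(V_\alpha,V_{\alpha'})\geq\delta$.
\end{itemize}
For (a), apply Lemma \ref{twist}(1) at $hx_0$ to a curve
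$\beta\in h\nu$, and use Lemma \ref{cobounded}. Property (b) is Lemma
\ref{twist}(2). On $V_{\alpha'}$ we have $\ell_\alpha>1>\ell_{\alpha'}$.
So (c) follows from Lemma \ref{twist}(1) with $\beta=\alpha'$, and (d)
follows from Lemma \ref{length}(2).

Call $r(\alpha)=d(\Orb,V_\alpha)$ the \emph{depth} of $\alpha$. We treat
the deepest curves first, and show by induction on $k\geq 0$ that there
is $\epsilon_k\in(0,\epsilon_0]$ with
\begin{equation}\label{induction}
\ell_\alpha\geq\epsilon_k\text{ on }C\quad\text{whenever }
r(\alpha)>R-k\delta.
\end{equation}
For $k>R/\delta$ this is the proposition. For $k=0$ it follows from Lemma
\ref{radius}. Assume (\ref{induction}) for some $k$, and let $\alpha$
satisfy $r(\alpha)>R-(k+1)\delta$. The set
\[U=\{x\in C\mid\ell_\alpha(x)<\epsilon_0\text{ or }
\theta_\alpha(x)>4n\}\]
is open in $C$ and disjoint from $\Orb$. We may assume that it is not
empty.

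\emph{Step 1: On $U$ we have
$\ell_\alpha\leq L=\epsilon_0\exp(c(\epsilon_k)R)$,} where
$c(\epsilon_k)$ is as in Lemma \ref{length}(3).

Let $x\in U$ with $\ell_\alpha(x)>\epsilon_0$, so that
$\theta_\alpha(x)>4n$. Connect $\Orb$ to $x$ by a geodesic of length at
most $R$. It is contained in $C$, and by (a) and (b) it meets $V_\alpha$.
Let $y$ be its last point in $V_\alpha$. On the subarc $[y,x]$ we have
$\ell_\alpha\geq\epsilon_0$, and hence $\theta_\alpha>3n$ by (b).

Suppose that $\alpha'$ crosses $\alpha$ and that $V_{\alpha'}$ meets
$[y,x]$. Then $r(\alpha')\leq R$, and (c) shows that $\theta_\alpha>2n$
on all of $V_{\alpha'}$. By (a) and (b), every geodesic of length at most
$R+1$ from $\Orb$ to $V_{\alpha'}$ passes through $V_\alpha$. Together
with (d) this gives
\[r(\alpha')\geq r(\alpha)+\delta>R-k\delta.\]
Thus $\ell_{\alpha'}\geq\epsilon_k$ on $C$ by the induction hypothesis.

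We conclude that along $[y,x]$, the curve $\alpha$ and all curves
crossing it have length at least $\epsilon_k$. Since
$\ell_\alpha(y)=\epsilon_0$, the claim follows from Lemma
\ref{length}(3).

\emph{Step 2: The diameter of $U$ is at most a number $D$ which does not
depend on $\alpha$.}

By Step 1, the set $\Upsilon(U)$ lies in a neighborhood of $\alpha$ in
$\mathcal C(S)$ whose radius is bounded in terms of $L$. The same then
holds for the image of the set of points of $\Orb$ within distance $R$ of
$U$. As the orbit map to $\mathcal C(S)$ is a quasi-isometric embedding,
this subset of $\Orb$ has bounded diameter. Now use Lemma \ref{radius}.

\emph{Step 3: The barrier.} Let $b=b(L)$ and $\phi$ be as in Proposition
\ref{barrier}, and choose $o\in U$. The function
$\psi=\phi+b\,d(\cdot,o)^2$ is continuous and convex on the set
$\{\ell_\alpha\leq L\}$, which contains $\overline U$. On $\overline U-U$
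we have $\epsilon_0\leq\ell_\alpha\leq L$ and $\theta_\alpha\leq 4n$, and
therefore
\[\psi\leq M=2\log(1/\epsilon_0)+4nL+b+bD^2.\]
By Lemma \ref{maxprinciple}, the same bound holds on $U$. Hence
$2\log(1/\ell_\alpha)\leq M+b$ on $U$, while $\ell_\alpha\geq\epsilon_0$
on $C-U$. Since $M$ and $b$ do not depend on $\alpha$, this proves
(\ref{induction}) for $k+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Let $G$ be convex cocompact and let $C$ be as above. A point $x\in C$ is
joined to some point $hx_0$ by a geodesic in $C$ of length at most $R$.
By Proposition \ref{thick} and Lemma \ref{length}(3), the curves of
$h\nu$ have uniformly bounded length at $x$. Since $\nu$ fills $S$, the
point $h^{-1}x$ lies in a fixed compact subset of $\T$. Thus $C/G$ is
compact.

Conversely, let $G$ act cocompactly on a non-empty closed convex set
$C\subset\T$. Then $C$ is a proper $\CAT(0)$-space, and $G$ is finitely
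generated and quasi-isometric to $C$. As the orbit map $\Mod\to\T$ is
Lipschitz, $G$ is undistorted in $\Mod$. An element of $G$ of infinite
order has an axis in $C$ (Proposition II.6.10 of \cite{BH99}). If a power
of this element fixed a curve, then the length of that curve would be
periodic along the axis, which contradicts strict convexity. So all
elements of infinite order are pseudo-Anosov. By the main theorem of
\cite{BBKL20}, a finitely generated undistorted subgroup with this
property is convex cocompact.

By cocompactness, the curvature near $C$ is bounded from above by a
negative constant. Thus (1) follows from the Cartan-Hadamard theorem
(Theorem II.4.1 of \cite{BH99}). Since $C$ is proper and convex in
$\Tbar$, the limit set of $G$ is $\partial C$, which is the Gromov
boundary of $G$. Two distinct points of $\partial C$ are joined by a line
in $C$. A second line with the same endpoints would bound a flat strip
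with the first, and this is impossible as the curvature of $\T$ is
negative.
\end{proof}

\section{The curvature of the Teichm\"uller curve}

From now on $S$ is closed. We begin with a criterion for negative
curvature on a surface bundle whose base has been made very large.

Let $\pi:E\to B$ be a smooth bundle with fiber $S$ over a Riemannian
manifold $(B,q)$. Suppose that we are given a horizontal distribution on
$E$, a family $\rho$ of metrics on the fibers, and a symmetric bilinear
form $k$ on the horizontal distribution. For small $\epsilon>0$ consider
the metric
\[q_\epsilon=\epsilon^{-2}\pi^*q+k+\rho,\]
for which horizontal and vertical vectors are orthogonal. We identify
tangent vectors of $B$ with their horizontal lifts.

Let $\gamma$ be the geodesic in $B$ with initial velocity $v$. Horizontal
transport trivializes $\pi^{-1}(\gamma)$ and turns $\rho$ into a path
$\rho_t$ of metrics on $S$. Put $A=\frac12\rho_t^{-1}\dot\rho_t$.
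Evaluating at $t=0$, we obtain two self-adjoint endomorphisms of the
tangent bundle of the fiber,
\[A_v=A,\qquad J_v=\dot A+A^2+\tfrac12\nabla^2\bigl(k(v,v)\bigr).\]
Here $\nabla$ is the Levi-Civita connection of the fiber, and $\nabla^2$
is the Hessian of a function on the fiber, viewed as an endomorphism. We
call $A_v$ a \emph{Codazzi tensor} if $\nabla A_v$ is totally symmetric.

\begin{proposition}\label{adiabatic}
Let $D\subset B$ be compact. For all sufficiently small $\epsilon$, the
following holds.
\begin{enumerate}
\item Assume that over $D$, the base and the fibers are negatively
curved, each $A_v$ is a Codazzi tensor, and $J_v$ is positive definite
for $v\not=0$. Then $q_\epsilon$ has negative sectional curvature on
$\pi^{-1}(D)$.
\item Let $F$ be a given smooth function on $B$ such that $\Hess F$ and
$A_{\grad F}$ are positive definite over $D$. Then the Hessian of
$F\circ\pi$ for $q_\epsilon$ is positive definite on $\pi^{-1}(D)$.
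\end{enumerate}
\end{proposition}
\begin{proof}
Choose normal coordinates on $B$ at a point of $D$, and trivialize $E$ by
horizontal transport along radial geodesics. We compute at points of the
central fiber. All error terms are uniform by compactness.

At such a point the first derivatives of $q$ vanish. So the Christoffel
symbols of the first kind $\Gamma_{IJ,M}$ of $q_\epsilon$ do not depend
on $\epsilon$. The inverse of $q_\epsilon$ is block diagonal, with
vertical block $\rho^{-1}$ and horizontal block
$\epsilon^2q^{-1}+O(\epsilon^4)$. The covariant curvature tensor $R$ is
the sum of a linear expression in the second derivatives of the metric
and of terms $q_\epsilon^{MN}\Gamma_{IJ,M}\Gamma_{KL,N}$. Hence in these
coordinates,
\begin{equation}\label{rough}
R=\epsilon^{-2}\pi^*R_q+O(1).
\end{equation}
For a geodesic $\gamma$ through the origin, the same formula shows that
the restriction of $R$ to the three-manifold $\pi^{-1}(\gamma)$ agrees
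with the intrinsic curvature tensor of $\pi^{-1}(\gamma)$ up to
$O(\epsilon^2)$. Indeed, the two differ only by terms in which $M,N$ are
horizontal.

Let $\gamma$ have unit speed and initial velocity $v$. The induced metric
is
\[N^2dt^2+\rho_t,\qquad N^2=\epsilon^{-2}+k(\dot\gamma,\dot\gamma),\]
and the shape operator of the fibers is $A/N$. We use the sign convention
for which $R(U,V,V,U)$ is the sectional curvature for orthonormal $U,V$.
Let $U,V,W$ be vertical unit vectors, with $U\perp V$, and let $K_\rho$
be the curvature of the fiber. By the equations of Gau\ss{}, Codazzi and
Riccati, the intrinsic curvature tensor $R'$ satisfies
\begin{align*}
R'(U,V,V,U)&=K_\rho-N^{-2}\det A,\\
R'(U,V,W,v)&=\pm N\rho\bigl(\nabla_U(A/N)V-\nabla_V(A/N)U,W\bigr),\\
R'(U,v,v,U)&=-\rho\bigl((\dot A-N^{-1}\dot NA+A^2+N\nabla^2N)U,U\bigr).
\end{align*}
Now $dN/N=O(\epsilon^2)$ and
$N\nabla^2N=\frac12\nabla^2(k(v,v))+O(\epsilon^2)$. Under the assumptions
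of (1), we obtain
\begin{equation}\label{fine}
\begin{aligned}
R(U,V,V,U)&=K_\rho+O(\epsilon^2),\qquad R(U,V,W,v)=O(\epsilon^2),\\
R(U,v,v,U)&=-\rho(J_vU,U)+O(\epsilon^2).
\end{aligned}
\end{equation}

A horizontal unit vector for $q_\epsilon$ has $q$-norm
$\epsilon+O(\epsilon^3)$. Thus (\ref{rough}) and (\ref{fine}) give the
following for some $c>0$. Vertical planes have curvature at most $-c$.
Horizontal planes, and planes spanned by a horizontal and a vertical
vector, have curvature at most $-c\epsilon^2$. On horizontal and vertical
unit vectors, a component of $R$ with one or three horizontal entries is
$O(\epsilon^3)$, and a component with two horizontal entries is
$O(\epsilon^2)$.

Given any tangent plane, choose an orthonormal basis of it which
diagonalizes the squared norm of the horizontal projection. It has the
form
\[e_1=\cos a\,X+\sin a\,U,\qquad e_2=\cos b\,Y+\sin b\,V,\]
where $X,Y$ are horizontal, $U,V$ are vertical, and those of the four
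vectors which occur with non-zero coefficient are orthonormal. Then
\[e_1\wedge e_2=h\,X\wedge Y+m_1X\wedge V+m_2\,U\wedge Y+s\,U\wedge V,\]
with $h^2+m_1^2+m_2^2+s^2=1$ and $m_1m_2=hs$. The cross terms with two
horizontal entries have the coefficients $hs$ and $m_1m_2$. So for some
$c'>0$, the curvature of the plane is at most
\[-c\epsilon^2(h^2+m_1^2+m_2^2)-cs^2+c'\epsilon^2|hs|+c'\epsilon^3.\]
Since $c'\epsilon^2|hs|\leq cs^2/2+O(\epsilon^4)$, this is at most
$-c\epsilon^2+O(\epsilon^3)$. Part (1) follows.

For (2), in our coordinates we have
\[\Hess(F\circ\pi)_{IJ}=(\pi^*\Hess F)_{IJ}-
\epsilon^2\sum_a\Gamma_{IJ,a}\,\partial_aF+O(\epsilon^4),\]
where $a$ runs through the horizontal indices. For vertical indices
$i,j$ we have $\Gamma_{ij,a}=-\rho(A_{\partial_a}\partial_i,\partial_j)$.
Thus in an orthonormal frame for $q_\epsilon$, the Hessian is $\epsilon^2$
times the block sum of $\Hess F$ and $A_{\grad F}$, up to
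$O(\epsilon^3)$.
\end{proof}

We apply this to the \emph{Teichm\"uller curve} $\pi:\mathcal V\to\T$,
using the Riemannian description of Teichm\"uller space \cite{Tr92}. Let
$\mathcal M$ be the space of hyperbolic metrics on $S$ and let
${\rm Diff}_0$ be the identity component of the diffeomorphism group.
Then $\T=\mathcal M/{\rm Diff}_0$ and
$\mathcal V=(\mathcal M\times S)/{\rm Diff}_0$. Each fiber carries its
hyperbolic metric $\rho$. Call a self-adjoint endomorphism
\emph{transverse traceless} if its trace and its divergence vanish. Such
an endomorphism is a Codazzi tensor. The transverse traceless directions
form the $L^2$-orthogonal complement of the ${\rm Diff}_0$-orbits in
$\mathcal M$. They define a horizontal distribution on $\mathcal V$ for
which $v\mapsto A_v$ identifies the tangent space of $\T$ with the space
of transverse traceless endomorphisms. Up to a constant factor, the
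Weil-Petersson metric is
\[q(v,w)=\int_S\tr(A_vA_w).\]

Let $\Delta=\tr\nabla^2$, and define the form $k$ by solving on each
fiber the equation
\[(\Delta-2)\,k(v,w)=-2\tr(A_vA_w).\]
Write $f_v=\frac12k(v,v)$. By the strong maximum principle, $f_v>0$
everywhere if $v\not=0$. All these data are smooth and invariant under
the action of $\Mod$ on $\mathcal V$.

The function $f_v$ is familiar. It occurs in Wolf's formula for the
Hessian of length \cite{Wf12}, and as the horizontal part of the
curvature of the relative canonical bundle \cite{Sc12}. To and Yeung
\cite{TY11} used K\"ahler metrics of a similar type to obtain negative
holomorphic bisectional curvature on Kodaira surfaces. The following
identity may be viewed as a pointwise version of Wolf's formula.

\begin{lemma}\label{jacobi}
On the Teichm\"uller curve we have $J_v=f_v\Id$.
\end{lemma}
\begin{proof}
Let $\rho_t$ be the horizontal lift to $\mathcal M$ of a geodesic, let
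$A=\frac12\rho_t^{-1}\dot\rho_t$, and write $f=f_v$. Since $\tr A=0$, the
area form is constant in $t$, and $\tr\dot A=0$. Differentiating the
symmetric tensor $\rho_tA$ shows that $\dot A$ is self-adjoint.

We claim that $\dot A$ is $L^2$-orthogonal to all transverse traceless
endomorphisms. Take any variation $x(t,s)$ of the geodesic with fixed
endpoints. Lift the curves $s\mapsto x(t,s)$ horizontally, starting at
$\rho_t$, to obtain metrics $\rho(t,s)$ with a common area form. Put
$A=\frac12\rho^{-1}\partial_t\rho$ and
$Z=\frac12\rho^{-1}\partial_s\rho$. We have
$\int_S\tr A^2\geq q(\partial_tx,\partial_tx)$, with equality for $s=0$.
So both sides have the same $s$-derivative at $s=0$. As
$\partial_sA=\partial_tZ+2[A,Z]$ and $\tr(A[A,Z])=0$, the vanishing of
the first variation of energy reads
\[0=\iint\tr(A\,\partial_tZ)=-\iint\tr(\dot AZ).\]
Here $Z$ is an arbitrary family of transverse traceless endomorphisms
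vanishing at the endpoints. This shows the claim.

Since $A$ is a Codazzi tensor, the Christoffel symbols of $\rho_t$
satisfy $\dot\Gamma^l_{ij}=\nabla_jA^l_i$, and in particular
$\dot\Gamma^i_{il}=0$. Differentiating the equation $\nabla_iA^i_j=0$ in
$t$ gives $\nabla_i\dot A^i_j=A^i_l\nabla_jA^l_i$, that is,
\[\operatorname{div}\dot A=\tfrac12\,d\tr A^2.\]
Let $H=\nabla^2f-\frac12(\Delta f)\Id$. As the curvature of the fiber is
$-1$, we have
\[\operatorname{div}H=\tfrac12\,d\Delta f-df=-\tfrac12\,d\tr A^2.\]
Thus $\dot A+H$ is transverse traceless. It is also orthogonal to all
transverse traceless endomorphisms, by the claim and by integration by
parts. Therefore $\dot A=-H$. Finally, $A^2=\frac12(\tr A^2)\Id$ because
$A$ is a traceless endomorphism of a plane, and so
\[J_v=\dot A+A^2+\nabla^2f=\tfrac12(\Delta f+\tr A^2)\Id=f\Id.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
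A pseudo-Anosov mapping class $\varphi$ has an axis $\gamma$ in $\T$
\cite{DW03}. Its mapping torus is the bundle
$\pi^{-1}(\gamma)/\langle\varphi\rangle$ over the circle
$\gamma/\langle\varphi\rangle$. Equip it with the metric
\[(\epsilon^{-2}+2f_{\dot\gamma})\,dt^2+\rho_t.\]
By Lemma \ref{jacobi} and Proposition \ref{adiabatic}(1), applied with a
one-dimensional base, the curvature is negative for small $\epsilon$. The
shape operator of the fibers is a multiple of the traceless endomorphism
$A$, so the fibers are minimal.
\end{proof}

\section{Surface group extensions}

Let $G<\Mod$ be convex cocompact, and let $C$ be as in Theorem
\ref{core}. By Section 5, the Teichm\"uller curve over $C$ carries a
negatively curved metric. This is not yet enough, since the preimage of a
convex set is in general not convex. Namely, in the vertical directions
the second fundamental form of its boundary is traceless. We correct this
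by inflating the fibers near the boundary. First we replace $C$ by a
smooth domain.

\begin{lemma}\label{smoothing}
There are a $G$-invariant convex open neighborhood $\Omega$ of $C$, a
smooth $G$-invariant function $F:\Omega\to\mathbb R$ and numbers $a<b$
with the following properties. We have $F<a$ on $C$, the action of $G$ on
$\{F\leq b\}$ is cocompact, and on $\{F\geq a\}$ the Hessian of $F$ is
positive definite and $dF\not=0$.
\end{lemma}
\begin{proof}
Write $r=d(\cdot,C)$. For small $\delta>0$ the action of $G$ on
$\{r\leq 5\delta\}$ is cocompact, so the curvature of this set is at most
$-\kappa^2$ for some $\kappa>0$. Let $0<r(x)\leq 4\delta$, and let $p$ be
the point of $C$ nearest to $x$. Let $\Sigma$ be the image under $\exp_p$
of a small disc in the hyperplane orthogonal to $[p,x]$. The signed
distance $r_\Sigma$ from $\Sigma$ is smooth near $[p,x]$. It is
non-positive on $C$ near $p$, since $C$ is convex. Hence $r\geq r_\Sigma$
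near $x$, with equality at $x$. The second fundamental form of $\Sigma$
vanishes at $p$. By Riccati comparison, the Hessian of $r_\Sigma$ at $x$
is at least $\kappa\tanh(\kappa r(x))$ orthogonally to $[p,x]$.
Consequently, on $\{\delta/2\leq r\leq 4\delta\}$ the second derivative
of $r^2$ along unit speed geodesics is bounded from below by a positive
constant, in the sense of support functions.

Now apply the Riemannian convolution of Greene and Wu \cite{GW76}. It
commutes with isometries. On compact sets it approximates a continuous
function uniformly by smooth functions, and these have positive definite
Hessian on any compact set near which a lower bound as above holds. We
obtain a smooth $G$-invariant function $F$ on $\Omega=\{r<3\delta\}$ with
$|F-r^2|<\delta^2$ whose Hessian is positive definite where
$r\geq\delta$. Take $a=2\delta^2$ and $b=4\delta^2$. If $x$ were a
critical point with $F(x)\geq a$, then $F$ would be increasing along the
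whole geodesic from $x$ to $C$, which is absurd.
\end{proof}

\begin{proposition}\label{convexbundle}
There is a $G$-invariant closed convex domain $D\subset\T$ with smooth
boundary such that $D/G$ is compact and $\pi^{-1}(D)\subset\mathcal V$
admits a $G$-invariant metric of negative sectional curvature with
strictly convex boundary.
\end{proposition}
\begin{proof}
Let $F,a,b$ be as in Lemma \ref{smoothing}. By cocompactness there are
$f_0,\lambda>0$ such that for all unit vectors $v$ based in
$\{F\leq b\}$, we have $f_v\geq f_0$ and the operator norm of $A_v$ is at
most $\lambda$ at every point of the fiber. Put
$\kappa=2\lambda^2/f_0$.

Choose a smooth concave non-increasing function $y$ on $\mathbb R$ with
$y=1$ on $(-\infty,a]$ and $y(b)=0$. On $(-\infty,b)$, the function
$\chi=-\kappa^{-1}\log y$ satisfies $\chi'\geq 0$ and
$\chi''\geq\kappa(\chi')^2$. Moreover, $\chi'(s)\to\infty$ as $s\to b$.
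Define $u=\chi\circ F$ on $\{F<b\}$. Since $F$ is convex wherever
$\chi'\circ F\not=0$, along any unit speed geodesic we have
\[u''\geq\kappa(u')^2.\]

Keep the horizontal distribution on $\mathcal V$, and replace $\rho$ and
$k$ by $e^{2u}\rho$ and $e^{2u}k$. The function $u$ is constant on each
fiber. So the fibers remain negatively curved, and both their connection
and the endomorphism $\nabla^2(k(v,v))$ are unchanged. By Lemma
\ref{jacobi}, the tensors of Proposition \ref{adiabatic} become
\[\hat A_v=A_v+u'\Id,\qquad
\hat J_v=\bigl(f_v+u''+(u')^2\bigr)\Id+2u'A_v,\]
where the derivatives are taken along the geodesic with initial velocity
$v$. The first is a Codazzi tensor. For unit vectors $v$, the second is
at least $f_0/2$, because
\[2\lambda|u'|\leq f_0/2+\kappa(u')^2\leq f_0/2+u''.\]

The norm of $\grad F$ has a positive lower bound on
$\{a\leq F\leq b\}$. Thus we can choose $b'\in(a,b)$ such that
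$\chi'(b')\Vert\grad F\Vert>\lambda$ on $\{F=b'\}$. Over this
hypersurface,
\[\hat A_{\grad F}=A_{\grad F}+\chi'(b')\Vert\grad F\Vert^2\Id\]
is positive definite. Let $D=\{F\leq b'\}$. It is convex, since $F$ has
no interior maximum of value bigger than $a$ along a geodesic in
$\Omega$. Apply part (1) of Proposition \ref{adiabatic} to a compact set
whose translates cover $D$, and part (2) to a compact set whose
translates cover $\partial D$. For small $\epsilon$, the metric
\[\epsilon^{-2}\pi^*q+e^{2u}(k+\rho)\]
has the required properties.
\end{proof}

It remains to attach funnels. Extension results of this kind are known
(see \cite{PV20}). We include the short argument, as we need equivariance
and pinching.

\begin{lemma}\label{funnel}
Let $M$ be a simply connected Riemannian manifold of negative curvature
with strictly convex boundary. Let $\Gamma$ act properly and cocompactly
on $M$ by isometries. Then $\Gamma$ acts properly by isometries on a
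Hadamard manifold of the same dimension and of pinched negative
curvature, and the action is cocompact on a non-empty closed convex
subset.
\end{lemma}
\begin{proof}
For small $\delta$, a collar of the boundary is
$[0,2\delta]\times\partial M$ with a metric $dr^2+q_r$, where the
boundary is $\{r=2\delta\}$ and the shape operators
$P=\frac12q_r^{-1}\partial_rq_r$ are positive definite. Choose a smooth
function $\sigma:[0,\infty)\to[0,2\delta]$ with $\sigma(r)=r$ for
$r\leq\delta$ which is constant for $r\geq 2\delta$. Let $\psi$ be a
smooth non-decreasing function which vanishes near $0$ and equals a large
constant $\Psi$ for $r\geq\delta$. Put $w(r)=\exp\int_0^r\psi\geq 1$, and
replace the collar by $[0,\infty)\times\partial M$ with the metric
$dr^2+w^2q_{\sigma(r)}$. The resulting manifold is complete and simply
connected, and $\Gamma$ acts on it properly by isometries.

For $r\leq\delta$, the new shape operator is $P+\psi\Id$. Any tangent
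plane has a new orthonormal basis
$\cos a\,\partial_r+\sin a\,w^{-1}U$, $w^{-1}V$, where $U,V$ are
orthonormal for $q_r$. Let $R$ be the old curvature tensor. Since $P>0$,
$w\geq 1$ and $\psi,\psi'\geq 0$, the equations of Gau\ss{}, Codazzi and
Riccati show that the new curvature of this plane is at most
\[R(Z,V,V,Z)-\psi^2<0,\qquad\text{where }
Z=\cos a\,\partial_r+\sin a\,w^{-1}U.\]
For $r\geq\delta$, the same equations show that all sectional curvatures
are $-\Psi^2+O(\Psi)$, uniformly in $r$. So for large $\Psi$ the
curvature is pinched between two negative constants. The complement of
$\{r>0\}$ is cocompact. It is connected and has convex boundary, and
hence it is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After rescaling, the convex set in (3) is a proper $\CAT(-1)$-space. So
(3) implies (2), and (2) implies (1).

Assume that $\Gamma$ is word hyperbolic. By Theorem 1.2 of \cite{FM02},
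the monodromy $\Gamma/\pi_1(S)\to\Mod={\rm Out}(\pi_1(S))$ has finite
kernel, and its image $G$ is convex cocompact. Let $\Gamma_G$ be the
preimage of $G$ in ${\rm Aut}(\pi_1(S))$. Conjugation defines a
surjection $\Gamma\to\Gamma_G$ with finite kernel.

Let $D$ be as in Proposition \ref{convexbundle}, and let $M$ be the
universal covering of $\pi^{-1}(D)$. It has dimension $6g-4$, negative
curvature and strictly convex boundary. Since $D$ is contractible, the
deck group is $\pi_1(S)$. The lifts to $M$ of the elements of $G$ form an
extension of $G$ by $\pi_1(S)$ which induces the given outer action. As
$\pi_1(S)$ has trivial center, this extension is $\Gamma_G$. Thus
$\Gamma_G$, and with it $\Gamma$, acts properly and cocompactly on $M$ by
isometries. Lemma \ref{funnel} yields (3).
\end{proof}

{\bf Remark:} 1) The construction only uses that $G$ is convex cocompact.
It therefore gives a new proof of Hamenst\"adt's theorem \cite{H05} that
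$\Gamma_G$ is word hyperbolic for such $G$.

2) A group which is virtually a closed hyperbolic surface group has a
characteristic subgroup of finite index which is the fundamental group of
a closed oriented surface. So hyperbolic extensions of cocompact Fuchsian
groups and of non-orientable closed hyperbolic surface groups are
$\CAT(-1)$ as well.

\begin{thebibliography}{BBKL20}

\bibitem[An94]{An94} A.~Ancona, {\em Convexity at infinity and Brownian
motion on manifolds with unbounded negative curvature}, Rev. Mat.
Iberoamericana 10 (1994).

\bibitem[A83]{A83} M.~Anderson, {\em The Dirichlet problem at infinity
for manifolds of negative curvature}, J. Differential Geom. 18 (1983).

\bibitem[BBKL20]{BBKL20} M.~Bestvina, K.~Bromberg, A.~Kent, C.~Leininger,
{\em Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. 760
(2020).

\bibitem[BF09]{BF09} M.~Bestvina, K.~Fujiwara, {\em A characterization of
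higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal.
19 (2009).

\bibitem[Bo94]{Bo94} B.~Bowditch, {\em Some results on the geometry of
convex hulls in manifolds of pinched negative curvature}, Comment. Math.
Helv. 69 (1994).

\bibitem[BH99]{BH99} M.~Bridson, A.~Haefliger, {\em Metric spaces of
non-positive curvature}, Springer, 1999.

\bibitem[BMM11]{BMM11} J.~Brock, H.~Masur, Y.~Minsky, {\em Asymptotics of
Weil-Petersson geodesics II: bounded geometry and unbounded entropy},
Geom. Funct. Anal. 21 (2011).

\bibitem[Bu92]{Bu92} P.~Buser, {\em Geometry and spectra of compact
Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CRS08]{CRS08} Y.~Choi, K.~Rafi, C.~Series, {\em Lines of minima
and Teichm\"uller geodesics}, Geom. Funct. Anal. 18 (2008).

\bibitem[DW03]{DW03} G.~Daskalopoulos, R.~Wentworth, {\em Classification
of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).

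\bibitem[FM02]{FM02} B.~Farb, L.~Mosher, {\em Convex cocompact subgroups
of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[GW76]{GW76} R.~Greene, H.~Wu, {\em $C^\infty$ convex functions
and manifolds of positive curvature}, Acta Math. 137 (1976).

\bibitem[GGH10]{GGH10} R.~Guo, S.~Gupta, Z.~Huang, {\em Curvatures on the
Teichm\"uller curve}, arXiv:1005.2356.

\bibitem[H05]{H05} U.~Hamenst\"adt, {\em Word hyperbolic extensions of
surface groups}, arXiv:math/0505244.

\bibitem[H10]{H10} U.~Hamenst\"adt, {\em Dynamical properties of the
Weil-Petersson metric}, Contemp. Math. 510 (2010); arXiv:0901.4301.

\bibitem[Ha15]{Ha15} J.~Hass, {\em Minimal fibrations of hyperbolic
3-manifolds}, preprint, 2015.

\bibitem[Hu07]{Hu07} Z.~Huang, {\em Average curvatures of Weil-Petersson
geodesics in Teichm\"uller space}, arXiv:math/0703775.

\bibitem[KL08]{KL08} A.~Kent, C.~Leininger, {\em Shadows of mapping class
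groups: capturing convex cocompactness}, Geom. Funct. Anal. 18 (2008).

\bibitem[KL24]{KL24} A.~Kent, C.~Leininger, {\em Atoroidal surface
bundles}, arXiv:2405.12067.

\bibitem[KS93]{KS93} N.~Korevaar, R.~Schoen, {\em Sobolev spaces and
harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993).

\bibitem[MM00]{MM00} H.~Masur, Y.~Minsky, {\em Geometry of the complex of
curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Mi96]{Mi96} Y.~Minsky, {\em Extremal length estimates and
product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem[Mj19]{Mj19} M.~Mj, {\em Cubulating surface-by-free groups}, with
an appendix by J.~Manning, M.~Mj and M.~Sageev, arXiv:1908.03545.

\bibitem[O26]{O26} OpenAI, {\em A hyperbolic group with no geometric
$\CAT(0)$ action}, preprint, September 2026, github.com/openai/math.

\bibitem[PV20]{PV20} S.~Pigola, G.~Veronelli, {\em The smooth Riemannian
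extension problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 20 (2020).

\bibitem[Sc12]{Sc12} G.~Schumacher, {\em Positivity of relative canonical
bundles and applications}, Invent. Math. 190 (2012).

\bibitem[Su14]{Su14} H.~Sultan, {\em Hyperbolic quasi-geodesics in
$\CAT(0)$ spaces}, Geom. Dedicata 169 (2014).

\bibitem[TY11]{TY11} W.-K.~To, S.-K.~Yeung, {\em K\"ahler metrics of
negative holomorphic bisectional curvature on Kodaira surfaces}, Bull.
Lond. Math. Soc. 43 (2011).

\bibitem[Tr92]{Tr92} A.~Tromba, {\em Teichm\"uller theory in Riemannian
geometry}, Birkh\"auser, 1992.

\bibitem[Wf12]{Wf12} M.~Wolf, {\em The Weil-Petersson Hessian of length
on Teichm\"uller space}, J. Differential Geom. 91 (2012).

\bibitem[WW19]{WW19} M.~Wolf, Y.~Wu, {\em Non-existence of geometric
minimal foliations in hyperbolic three-manifolds}, arXiv:1901.02983.

\bibitem[W87]{W87} S.~Wolpert, {\em Geodesic length functions and the
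Nielsen problem}, J. Differential Geom. 25 (1987).

\bibitem[W08]{W08} S.~Wolpert, {\em Behavior of geodesic-length functions
on Teichm\"uller space}, J. Differential Geom. 79 (2008).

\end{thebibliography}

\end{document}
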